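\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\MM}{\mathcal M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\veps}{\varepsilon}

\title[Pair correlation of simple closed geodesics]{Pair correlation of simple closed geodesics\\ on a hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The simple closed geodesics of a given topological type and of length at most $L$ on a closed hyperbolic surface form a finite subset of the sphere of projective measured laminations. The pair correlation of this set is shown to be Poissonian, for every surface and every type. The result holds at the mean spacing, and in fact at every scale $\delta\to0$ with $\delta L^2\to\infty$, which is the optimal range. Thus the repulsion between Farey fractions, which are the slopes of simple closed geodesics on a torus, disappears in higher genus. As a consequence, Mirzakhani's frequencies hold in almost all balls that are large compared with the mean spacing.
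\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ denote a closed hyperbolic surface of genus $g\geqslant2$ and $\Gamma$ its mapping class group, and put
\[
d=6g-6,\qquad n=d-1 .
\]
Let $\ML$ be the space of measured laminations on $\Sigma$, with length function $\ell$, and let $\ML(\Z)$ be the set of simple multicurves with positive integer weights. A \emph{topological type} is an orbit $\OO\subset\ML(\Z)$ of $\Gamma$, for instance the set of nonseparating simple closed geodesics. Every multicurve has a direction in the $n$-dimensional sphere $\PML$ of projective laminations. In this paper we determine the pair correlation of the directions of the multicurves of a given type, ordered by length.

The question is local, so we fix a chart. The positive weights on a complete train track identify an open subset of $\ML$ with an open convex cone $V\subset\R^d$, and the integral multicurves in it with $V\cap\Z^d$ (see \cite{PH}). Choose the basis of $\Z^d$ so that the first coordinate of $x=(x_0,\overline x)$ is positive on $\overline V\setminus\{0\}$. The direction of $x$ is then
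\[
[x]=\overline x/x_0\in\R^n,
\]
and it ranges over a bounded open convex set $P$. Denote
\[
\OO_L=\{\gamma\in\OO\cap V:\ell(\gamma)\leqslant L\},\qquad
\rho(p)=\frac1{d\,\ell(1,p)^d}\quad(p\in P).
\]

Mirzakhani \cite{Mi1} proved that the rational points $[\gamma]$ are equidistributed: there is a constant $c_\OO>0$ such that
\begin{equation}\label{1.1}
\lim_{L\to\infty}\frac1{L^d}\sum_{\gamma\in\OO_L}\varphi([\gamma])
=c_\OO\int_P\varphi(p)\rho(p)\,dp,\qquad\varphi\in C_c(P).
\end{equation}
Eskin, Mirzakhani and Mohammadi \cite{EMM} obtained a power saving in the underlying count. This gives information at scales $L^{-\kappa}$ for a small unspecified $\kappa>0$. The mean spacing of the points $[\gamma]$ is much smaller, of order $L^{-d/n}$, and we know of no earlier determination of any of their statistics at that scale.

On a torus the simple closed curves are the primitive vectors of $\Z^2$, and their directions are the Farey fractions. Their pair correlation was computed by Boca and Zaharescu \cite{BZ}. It vanishes near zero, so it is not Poissonian. Directions of lattice points in higher dimensions have been studied through dynamics on spaces of lattices by Marklof and Str\"ombergsson \cite{MS}, Marklof \cite{Mar}, and Kim and Marklof \cite{KM}. Those methods apply to $V\cap\Z^d$, but they do not distinguish the topological types inside it.

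The main result treats two types $\OO,\OO'$, possibly equal, at an arbitrary scale $\delta$. For $\varphi\in C_c(P\times\R^n)$ define
\begin{equation}\label{1.2}
R_{L,\delta}(\varphi)=\frac1{\delta^nL^{2d}}
\sum_{\substack{\alpha\in\OO_L,\ \beta\in\OO'_L\\ [\alpha]\neq[\beta]}}
\varphi\bigg([\alpha],\frac{[\beta]-[\alpha]}{\delta}\bigg).
\end{equation}

\begin{theorem}\label{T1}
Suppose that $\delta=\delta(L)\to0$ and $\delta L^2\to\infty$. Then
\begin{equation}\label{1.3}
\lim_{L\to\infty}R_{L,\delta}(\varphi)
=c_\OO c_{\OO'}\int_P\int_{\R^n}\varphi(p,u)\rho(p)^2\,du\,dp .
\end{equation}
\end{theorem}

The right-hand side is the value for independent random points with the densities in \eqref{1.1}. Since $d/n<2$, the mean spacing $\delta=L^{-d/n}$ is allowed, and so the pair correlation is Poissonian. On the torus, by contrast, the mean spacing lies at the excluded endpoint $\delta\asymp L^{-2}$.

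The range cannot be enlarged. Distinct rational points with denominators $O(L)$ are at distance $\gg L^{-2}$. Hence, if $\delta L^2$ stays bounded, the sum \eqref{1.2} vanishes for every $\varphi$ supported close enough to $u=0$.

The proof also describes how two neighbors meet. A pair $(\alpha,\beta)$ which fills $\Sigma$ is dual to a surface tiled by $i(\alpha,\beta)$ squares, where $i$ is the intersection number. Rescaling this surface gives a point $q(\alpha,\beta)$ in the moduli space $\QQ_1$ of quadratic differentials of area one. Let $m_1$ be the Masur--Veech probability measure on $\QQ_1$.

\begin{theorem}\label{T2}
Let $H$ be a bounded continuous function on $\QQ_1$. If the sum \eqref{1.2} is restricted to filling pairs and weighted by $H(q(\alpha,\beta))$, then Theorem \ref{T1} holds with the right-hand side multiplied by $\int H\,dm_1$.
\end{theorem}

Next we count points in a small random ball. Fix a closed ball $K\subset P$ and choose $p\in K$ uniformly. Let $N_L(p,s)$ be the number of $\gamma\in\OO_L$ for which $[\gamma]$ lies in the ball with center $p$ and volume $s/(c_\OO\rho(p)L^d)$.

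\begin{cor}\label{C1}
As $L\to\infty$ the following hold.
\begin{enumerate}
\item[(i)] For fixed $s>0$, the mean and the variance of $N_L(p,s)$ both tend to $s$.
\item[(ii)] If $s\to\infty$, however slowly, and $s=o(L^d)$, then $N_L(p,s)/s\to1$ in probability.
\item[(iii)] For fixed $s\geqslant1$, every limit point of the probability that $N_L(p,s)=0$ lies between $c/s$ and $1/(1+s)$, where $c>0$ does not depend on $s$.
\end{enumerate}
\end{cor}

For example, in genus two the ratio of separating to nonseparating simple closed geodesics tends to $1/48$ (see \cite{AH,DGZZ2}). By (ii) the same ratio is found in almost all balls of radius $\delta\to0$, as soon as $\delta L^{6/5}\to\infty$. By (iii) large holes are much more frequent than for a Poisson process, so the agreement with that process does not extend to all local statistics. We do not determine the higher correlations, and our proof gives no rate of convergence.

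We now outline the proof. We group the pairs $(\alpha,\beta)$ by their relative position, that is by their $\Gamma$-orbit, count within each group, and then sum. This technique was used for angles in hyperbolic lattices by Boca, Pa\c sol, Popa and Zaharescu \cite{BPPZ}, and by Kelmer and Kontorovich \cite{KK}. Here a relative position is a square-tiled surface $S$, as recalled in Section \ref{S2}. The types of $\alpha$ and $\beta$ depend only on $S$. They are asymptotically independent when $S$ is chosen uniformly, by the work of Delecroix, Goujard, Zograf and Zorich \cite{DGZZ1} and of Arana-Herrera \cite{AH}. The difficulty is to show that the condition of being close in $\PML$, which may be satisfied by as few as $L^{2+o(1)}$ pairs, does not bias $S$.

In Section \ref{S3} we show that two nearby laminations are, in general, two nearby directions on one flat surface. Section \ref{S4} contains the elementary lattice point estimates that control the exceptions. The number of close pairs in position $S$ then becomes an integral over a horocycle arc of length about $1/\delta$. In Section \ref{S5} we prove that this arc equidistributes for most $S$, with no relation required between its length and the area of $S$. This uniformity is responsible for the optimal range. The theorems are proved in Section \ref{S6}, and Corollary \ref{C1} in Section \ref{S7}.

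The only properties of $\ell$ that we use are continuity, positivity and homogeneity. The results therefore also hold for metrics of variable negative curvature. Implied constants may depend on $\ell$, the chart, the types and the test functions.

\section{Pairs of multicurves and square-tiled surfaces}\label{S2}

In this section we fix notation and state the known results on which the proof rests. Let $\mu$ be the Thurston measure on $\ML$, normalized to be Lebesgue measure in charts such as $V$. Mirzakhani's theorem \cite[Theorem 1.3]{Mi1} says that
\begin{equation}\label{2.1}
\lim_{L\to\infty}\frac1{L^d}\sum_{\gamma\in\OO}\Phi(\gamma/L)=c_\OO\int\Phi\,d\mu,
\qquad\Phi\in C_c(\ML).
\end{equation}
The same holds for the sum over all of $\ML(\Z)$, with constant $1$.

We identify measured laminations with measured foliations. A nonzero holomorphic quadratic differential $q$ has flat coordinates $X+iY$, and hence two measured foliations $|dX|$ and $|dY|$. By the theorems of Hubbard--Masur \cite{HM} and Gardiner--Masur \cite{GM}, the map
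\[
q\longmapsto(|dX|,|dY|)
\]
is a $\Gamma$-equivariant homeomorphism from the space of marked differentials onto the open set $Q\subset\ML\times\ML$ of filling pairs. It takes area to intersection number. It takes surfaces tiled by unit squares to the set $Q(\Z)$ of filling pairs of integral multicurves (see \cite[\S1]{AH}). We identify the two spaces. The group $\Gamma$ acts properly discontinuously on $Q$, and we put $\QQ=\Gamma\backslash Q$.

The group $\mathrm{GL}_2^+(\R)$ acts on $Q$ through its linear action on the column $(X,Y)^t$. This action commutes with $\Gamma$, and $\SL_2(\Z)$ preserves $Q(\Z)$. Denote
\[
G=\SL_2(\R),\qquad
u_\lambda=\begin{pmatrix}1&0\\ \lambda&1\end{pmatrix},\qquad
a_\delta=\begin{pmatrix}\delta^{1/2}&0\\0&\delta^{-1/2}\end{pmatrix}.
\]

Consider on $Q$ the measure $m=\mu\times\mu$ and, for $A\geqslant1$, the counting measures
\[
\nu_A(\Phi)=\frac1{A^d}\sum_{S\in Q(\Z)}\Phi(A^{-1/2}S),\qquad
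\nu'_A(\Phi)=\frac1{A^d}\sum_{S\in Q\cap(\OO\times\OO')}\Phi(A^{-1/2}S).
\]
A $\Gamma$-invariant Radon measure $\nu$ on $Q$ induces a measure on $\QQ$, denoted by the same letter and characterized by
\begin{equation}\label{2.2}
\int_\QQ\sum_{M\in\Gamma}\Phi(Mq)\,d\nu(q)=\int_Q\Phi\,d\nu,\qquad\Phi\in C_c(Q).
\end{equation}

The measure $m$ is the Masur--Veech measure (see \cite{Mi2,AH}). It is $G$-invariant and gives full measure to the differentials with simple zeros. On $\QQ$ it is the product of $m_1$ and a measure in the area variable. By the theorems of Masur \cite{Mas} and Veech \cite{Ve}, the set $\QQ_{\leqslant C}$ of differentials of area at most $C$ has finite measure, and $G$ acts ergodically on $(\QQ_1,m_1)$. By the Mautner phenomenon, so does the flow $u_\lambda$. Finally, the Masur--Veech volume is computed by counting square-tiled surfaces (see \cite[\S1.2]{DGZZ2} and \cite[\S1]{AH}):
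\begin{equation}\label{2.3}
\lim_{A\to\infty}\nu_A(\QQ_{\leqslant C})=m(\QQ_{\leqslant C}).
\end{equation}

\begin{lemma}\label{L2}
If $F$ is a bounded continuous function on $\QQ$ which vanishes outside some $\QQ_{\leqslant C}$, then as $A\to\infty$,
\[
\int_\QQ F\,d\nu_A\to\int_\QQ F\,dm,\qquad
\int_\QQ F\,d\nu'_A\to c_\OO c_{\OO'}\int_\QQ F\,dm .
\]
\end{lemma}

\begin{proof}
For compactly supported $F$ this follows from \eqref{2.2} and from \eqref{2.1}, applied in each factor with $L=\sqrt A$. Given $\veps>0$, choose a continuous function $0\leqslant\chi\leqslant1$ with compact support in $\QQ_{\leqslant C}$ and $\int\chi\,dm>m(\QQ_{\leqslant C})-\veps$. By \eqref{2.3}, the integral of $1-\chi$ over $\QQ_{\leqslant C}$ with respect to $\nu_A$ is less than $2\veps$ for large $A$. The same is true for $\nu'_A\leqslant\nu_A$. It remains to apply the compactly supported case to $\chi F$.
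\end{proof}

\section{The relative position of two nearby laminations}\label{S3}

Call an open set $U\subset V\times\R^d$ \emph{regular} if there are a number $\veps_0>0$ and a homeomorphism $\iota$ from $U$ onto an open subset of $Q$ such that, for all $(x,v)\in U$ and $|\veps|<\veps_0$,
\begin{equation}\label{3.1}
\text{the foliation }|dX+\veps\,dY|\text{ of the surface }\iota(x,v)\text{ equals }x+\veps v\in V.
\end{equation}
Denote $U^-=\{(x,-v):(x,v)\in U\}$.

\begin{lemma}\label{L3}
The union of the sets $U$ and $U^-$, over all regular $U$, has full Lebesgue measure in $V\times\R^d$.
\end{lemma}

This is a form of the known parametrization of the differentials with a given foliation; compare \cite{Mi2,MW,CF}. We derive the statement that we need from two standard facts.

Near a differential $q$ with simple zeros, the cohomology classes of $dX$ and $dY$ on the orientation double cover are local coordinates on $Q$. We denote these classes by $X$ and $Y$. They lie in the anti-invariant part $W$ of the real cohomology, which has dimension $d$. The intersection form $\omega$ on $W$ satisfies $\omega(X,Y)\neq0$. Write $f(q)\in\ML$ for the foliation $|dX|$, and $q_t=\operatorname{diag}(e^t,e^{-t})q$.

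\begin{enumerate}
\item[(a)] Suppose that $|dX|$ has no saddle connections. Near $q$, the foliation $f$ depends only on the class $X$, and $X$ is a linear train track coordinate on a neighborhood of $f(q)$ in $\ML$. The track is dual to a triangulation of $q$ by saddle connections, and its weights are the $X$-widths of the edges. See \cite{Mi2} and \cite[\S\S5--6]{EMM}.

\item[(b)] If $v'\in W$ is nonzero and $\omega$-orthogonal to $X$ and $Y$, then its Hodge norm at $q_t$ satisfies $\frac d{dt}\log\|v'\|_{q_t}\leqslant\Lambda(q_t)$. Here $\Lambda$ is a continuous function on the stratum in moduli space, and $\Lambda<1$ everywhere. This is Forni's estimate \cite[\S2]{Fo}, applied on the double cover.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{L3}]
Since $m=\mu\times\mu$, Fubini's theorem and Poincar\'e recurrence show that almost every $x\in V$ has the following properties. Its coordinates are linearly independent over the rationals. It equals $f(q)$ for a differential $q$ with simple zeros, for which $|dX|$ has no saddle connections. The image of the ray $(q_t)_{t\geqslant0}$ in moduli space spends an infinite amount of time in a compact subset of the stratum. Fix such $x$ and $q$.

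The foliation $x$ admits no Whitehead moves, so (a) applies at every point $q'$ of the fiber $f^{-1}(x)$. Changes of train track coordinates are piecewise linear, with pieces bounded by rational hyperplanes. They are therefore linear near $x$. Hence there is a unique linear isomorphism $T:W\to\R^d$ such that $f=TX$ in a neighborhood of $q'$. The map $(TX,TY)$ is a local homeomorphism at $q'$. Its inverse satisfies \eqref{3.1}, because $|dX+\veps\,dY|$ is the value of $f$ at the nearby surface with periods $(X+\veps Y,Y)$. Thus $(x,TY)$ lies in a regular set.

By its uniqueness, $T$ is constant under parallel transport along paths in $f^{-1}(x)$. Use it at $q$ to identify $W$ with $\R^d$, and let $(X,Y)$ now denote the periods of $q$. It suffices to prove that if $\omega(X,v)\neq0$, then some path in $f^{-1}(x)$ leads from $q$ to a surface with periods $(X,v)$ or $(X,-v)$. After changing the sign of $v$ if necessary, we can write
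\[
v=rX+s(Y+v'),\qquad s>0,\qquad\omega(X,v')=\omega(Y,v')=0 .
\]
By (b) and recurrence, $e^{-t}\|v'\|_{q_t}\to0$. Over a compact subset of the stratum, period coordinates are defined on Hodge balls of a uniform radius. So for a suitable large $t$ there is a path starting at $q_t$ with periods
\[
\big(e^tX,\ e^{-t}(Y+\sigma v')\big),\qquad0\leqslant\sigma\leqslant1 .
\]
The set of $\sigma$ at which $f=e^tx$ is closed, and it is open by (a). It is therefore all of $[0,1]$. Applying $\operatorname{diag}(e^{-t},e^t)$, we obtain a path in $f^{-1}(x)$ from $q$ to a surface with periods $(X,Y+v')$. Finally apply $\left(\begin{smallmatrix}1&0\\ r&s\end{smallmatrix}\right)$, which lies in a connected group preserving $f$. The resulting periods are $(X,v)$.
\end{proof}

\section{Counting nearly parallel lattice points}\label{S4}

In this section the topological types play no role. We use twice the elementary fact that a symmetric convex planar region of area $a$, which contains two independent vectors of a lattice of covolume $b$, contains $O(a/b)$ points of that lattice.

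\begin{lemma}\label{L4}
Let $L_1,L_2>0$ and $0<\delta\leqslant1$. The number of pairs $x,y\in V\cap\Z^d$ with $x_0\leqslant L_1$, $y_0\leqslant L_2$ and $0<|[x]-[y]|\leqslant\delta$ is $\ll\delta^n(L_1L_2)^d$.
\end{lemma}

\begin{proof}
By dyadic subdivision we may assume that $x_0\asymp L_1$ and $y_0\asymp L_2$. The ratio $y_0/x_0$ is within $\delta L_2/L_1$ of one of $O(1/\delta)$ fixed numbers $\lambda$. For this $\lambda$ and every coordinate $j$,
\[
x_j\ll L_1,\qquad y_j-\lambda x_j\ll\delta L_2 .
\]
The $d$ points $(x_j,y_j)\in\Z^2$ thus lie in a symmetric parallelogram of area $O(\delta L_1L_2)$. They span $\R^2$ because $[x]\neq[y]$. So each $\lambda$ accounts for $O((\delta L_1L_2)^d)$ pairs.
\end{proof}

Now let $\delta$ be as in Theorem \ref{T1}, and put $A=\delta L^2$. For a bounded function $w$ on pairs of multicurves and for $\Psi\in C_c(V\times\R^d\times(0,\infty))$, define
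\begin{equation}\label{4.1}
\MM_L(\Psi;w)=\frac1{A^d}
\sum_{\substack{x,y\in V\cap\Z^d\\ [x]\neq[y]}}w(x,y)
\int_0^\infty\Psi\bigg(\frac xL,\frac{y-\lambda x}{\delta L},\lambda\bigg)d\lambda .
\end{equation}
For large $L$, the condition $x,y\in V$ is already forced by the support of $\Psi$.

\begin{lemma}\label{L5}
We have $\lim_{L\to\infty}\MM_L(\Psi;1)=\int\Psi$.
\end{lemma}

\begin{proof}
For fixed $\lambda$, the sum runs over the $d$-tuples which span $\R^2$ in the lattice
\[
\mathcal L_\lambda=\bigg\{\bigg(\frac kL,\frac{l-\lambda k}{\delta L}\bigg):k,l\in\Z\bigg\}
\]
of covolume $1/A$. The support of $\Psi$ confines these tuples to a fixed disc. After division by $A^d$ the sum is therefore bounded, uniformly in $\lambda$ and $L$.

Suppose that $\mathcal L_\lambda$ has no nonzero vector shorter than $A^{-3/4}$. Then it has a basis of vectors of length $O(A^{-1/4})$. The normalized sum is a Riemann sum, and it equals $\iint\Psi(\xi,v,\lambda)\,d\xi\,dv+o(1)$ uniformly. The omitted tuples do not affect this, since they lie in a fixed closed null set.

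For any other $\lambda$ there is $(k,l)\neq(0,0)$ with $0\leqslant k\leqslant LA^{-3/4}$ and $|l-\lambda k|\leqslant\delta LA^{-3/4}$. The last bound equals $\delta^{1/4}L^{-1/2}<1$, so $k\neq0$. In a bounded interval, each $k$ accounts for a set of $\lambda$ of measure $O(\delta LA^{-3/4})$. The exceptional $\lambda$ thus have total measure $O(A^{-1/2})$, which tends to zero.
\end{proof}

\section{Horocycle arcs issuing from square-tiled surfaces}\label{S5}

For $F\in C_c(\QQ)$, let $\overline F(q)$ be the Masur--Veech mean of $F$ over the differentials with the same area as $q$. This is a bounded, continuous, $G$-invariant function.

\begin{proposition}\label{P6}
Let $F\in C_c(\QQ)$ and $\psi\in C_c(\R)$. If $\delta\to0$ and $A\to\infty$, at unrelated rates, then
\[
\int_\QQ\bigg|\int_\R\psi(\lambda)F(a_\delta u_\lambda q)\,d\lambda
-\overline F(q)\int_\R\psi\bigg|\,d\nu_A(q)\longrightarrow0 .
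\]
\end{proposition}

The proof passes from $\SL_2(\Z)$-invariant to $G$-invariant measures, as in \cite{EO}, and uses the thickening argument of Margulis and of \cite{EMc}. Ergodicity of the horocycle flow was applied to square-tiled surfaces in \cite{DGZZ1}.

\begin{proof}
Put $F_0=F-\overline F$ and
\[
J(q)=\int_\R\psi(\lambda)F_0(a_\delta u_\lambda q)\,d\lambda .
\]
We must show that $\int|J|\,d\nu_A\to0$. All functions below vanish outside a fixed set $\QQ_{\leqslant C}$, whose $\nu_A$-measure is bounded.

Since $\nu_A$ is invariant under $\SL_2(\Z)$, we can define the $G$-invariant measure
\[
\widetilde\nu_A=\int_{G/\SL_2(\Z)}h_*\nu_A\,dh,
\]
where $dh$ is the invariant probability measure. Lemma \ref{L2} applies to each translate of a test function, and $m$ is $G$-invariant. By dominated convergence, the first limit in Lemma \ref{L2} also holds with $\widetilde\nu_A$ in place of $\nu_A$.

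We first treat $\widetilde\nu_A$. Fix $T>0$ and consider the bounded continuous function
\[
F_T(q)=\bigg|\frac1T\int_0^TF_0(u_sq)\,ds\bigg| .
\]
In the definition of $J$, replace $\lambda$ by $\lambda+\delta s$ and average over $s\in[0,T]$. Since $a_\delta u_{\lambda+\delta s}=u_sa_\delta u_\lambda$ and $\psi$ is uniformly continuous,
\[
|J(q)|\leqslant\int_\R|\psi(\lambda)|F_T(a_\delta u_\lambda q)\,d\lambda+o(1)
\]
uniformly in $q$. The invariance of $\widetilde\nu_A$ now removes the dependence on $\delta$, and we find
\[
\limsup\int|J|\,d\widetilde\nu_A
\leqslant\|\psi\|_1\lim_{A\to\infty}\int F_T\,d\widetilde\nu_A
=\|\psi\|_1\int F_T\,dm .
\]
The function $F_0$ has mean zero on every level set of the area. By the ergodic theorem the last integral tends to zero as $T\to\infty$. Hence
\begin{equation}\label{5.1}
\int|J|\,d\widetilde\nu_A\longrightarrow0 .
\end{equation}

To return to $\nu_A$, take $h=\left(\begin{smallmatrix}h_1&h_2\\ h_3&h_4\end{smallmatrix}\right)\in G$ near the identity and $\lambda$ in the support of $\psi$. A direct calculation gives
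\[
a_\delta u_\lambda h=
\begin{pmatrix}r^{-1}&\delta h_2\\0&r\end{pmatrix}a_\delta u_{\lambda'},
\qquad r=\lambda h_2+h_4,\qquad\lambda'=\frac{\lambda h_1+h_3}{r}.
\]
The triangular matrix is close to the identity, uniformly for $\delta\leqslant1$. The map $\lambda\mapsto\lambda'$ is $C^1$-close to the identity. Moreover $F_0$ is uniformly continuous under the action of $G$. So for each $\veps>0$ there is a neighborhood $B$ of the identity such that
\[
|J(hq)-J(q)|\leqslant\veps\qquad(h\in B,\ q\in\QQ,\ \delta\leqslant1).
\]
We may assume that $B$ injects into $G/\SL_2(\Z)$. Averaging over $h\in B$ yields
\[
\int|J|\,d\nu_A\leqslant\veps\,\nu_A(\QQ_{\leqslant C})
+\frac1{\Vol(B)}\int|J|\,d\widetilde\nu_A ,
\]
and the proposition follows from \eqref{5.1}.
\end{proof}

\section{Pair correlation of $\{[\gamma]\}$}\label{S6}

We prove the two theorems together. Let $H$ be as in Theorem \ref{T2}, regarded as a scale-invariant function on $Q$ and on $\QQ$. Extend it by an arbitrary constant to the pairs that do not fill. Denote
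\[
w(x,y)=1_\OO(x)1_{\OO'}(y)H(x,y),\qquad
c_w=c_\OO c_{\OO'}\int H\,dm_1 .
\]
Theorem \ref{T1} is the case where $H=1$ on all pairs. Theorem \ref{T2} is the case where $H$ is extended by zero. Throughout this section $A=\delta L^2$.

\subsection{The sum over relative positions}

\begin{proposition}\label{P7}
For every $\Psi\in C_c(V\times\R^d\times(0,\infty))$,
\[
\lim_{L\to\infty}\MM_L(\Psi;w)=c_w\int\Psi .
\]
\end{proposition}

\begin{proof}
Lemma \ref{L5} gives $\limsup|\MM_L(\Psi;w)|\leqslant\|w\|_\infty\int|\Psi|$. It is therefore enough to treat a family of functions whose span is dense in $L^1$. By Lemma \ref{L3} and a partition of unity, we may take
\[
\Psi(\xi,v,\lambda)=\Phi(\xi,v)\psi(\lambda),
\]
where $\psi\in C_c(0,\infty)$, and $\Phi$ has compact support in $U$ or in $U^-$ for a regular set $U$.

Suppose first that the support is in $U$. Let $\Phi_0\in C_c(Q)$ be $\Phi\circ\iota^{-1}$, extended by zero. Take $(\xi,v)\in\operatorname{supp}\Phi$ and $\lambda\in\operatorname{supp}\psi$, and consider the surface
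\begin{equation}\label{6.1}
S=\begin{pmatrix}L&0\\ \lambda L&\delta L\end{pmatrix}\iota(\xi,v)
=A^{1/2}u_\lambda a_\delta^{-1}\iota(\xi,v).
\end{equation}
For large $L$ we have $\delta/\lambda<\veps_0$. By \eqref{3.1}, the two foliations of $S$ are then
\[
x=L\xi,\qquad y=\lambda L\Big(\xi+\frac\delta\lambda v\Big)=\lambda x+\delta Lv .
\]
In other words, $S$ is the pair $(x,y)$. So for each $\lambda$, the pairs contributing to \eqref{4.1} are filling, and they are exactly the $S\in Q(\Z)$ for which $\Phi_0(a_\delta u_{-\lambda}A^{-1/2}S)\neq0$. This gives the identity
\[
\MM_L(\Psi;w)=\frac1{A^d}\sum_{S\in Q(\Z)}w(S)
\int\psi(\lambda)\Phi_0(a_\delta u_{-\lambda}A^{-1/2}S)\,d\lambda .
\]
The weight $w$ is $\Gamma$-invariant. Put $F=\sum_{M\in\Gamma}\Phi_0\circ M\in C_c(\QQ)$. Grouping the pairs into $\Gamma$-orbits by \eqref{2.2}, we obtain
\begin{equation}\label{6.2}
\MM_L(\Psi;w)=\int_\QQ H(q)\int\psi(\lambda)F(a_\delta u_{-\lambda}q)\,d\lambda\,d\nu'_A(q).
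\end{equation}
Since $\nu'_A\leqslant\nu_A$, Proposition \ref{P6} allows us to replace the inner integral by $\overline F(q)\int\psi$, with an error $o(1)$. Now apply Lemma \ref{L2} to $H\overline F$. As $H$ is scale-invariant and $\overline F$ depends only on the area, we find
\[
\lim_{L\to\infty}\MM_L(\Psi;w)
=c_\OO c_{\OO'}\int\psi\int_\QQ H\overline F\,dm
=c_w\int\psi\int_\QQ F\,dm .
\]
The same argument with $w=1$ and with $\nu_A$ shows that $\MM_L(\Psi;1)$ tends to $\int\psi\int F\,dm$. By Lemma \ref{L5} this product equals $\int\Psi$, as required.

If the support is in $U^-$, define $\Phi_0(\iota(\xi,v))=\Phi(\xi,-v)$ and replace $\lambda$ by $-\lambda$ in \eqref{6.1}. The second foliation of $S$ becomes
\[
|-\lambda L\,dX+\delta L\,dY|=\lambda L\,\big|dX-\tfrac\delta\lambda\,dY\big|=\lambda x-\delta Lv .
\]
Hence \eqref{6.2} holds with $u_\lambda$ in place of $u_{-\lambda}$, and the rest is unchanged.
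\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
By linearity we may assume that $\varphi\geqslant0$ and $w\geqslant0$. Take $\chi\in C_c(V)$, and $\eta\in C_c(\R)$ with $\int\eta=1$. We apply Proposition \ref{P7} to
\[
\Psi(\xi,v,\lambda)=\xi_0\,\eta(v_0)\,\chi(\xi)\,\chi(\lambda\xi)\,
\varphi\bigg([\xi],\frac{\overline v-v_0[\xi]}{\lambda\xi_0}\bigg).
\]
Let $\xi=x/L$ and $v=(y-\lambda x)/(\delta L)$, with $v$ bounded and $\lambda\xi_0\asymp1$. Then $\lambda\xi=y/L+O(\delta)$, and
\[
\frac{\overline v-v_0[\xi]}{\lambda\xi_0}
=\frac{y_0}{\lambda x_0}\cdot\frac{[y]-[x]}\delta
=\big(1+O(\delta)\big)\frac{[y]-[x]}\delta .
\]
Also $dv_0=-\xi_0\,d\lambda/\delta$ for fixed $x$ and $y$. By uniform continuity, the integral over $\lambda$ in \eqref{4.1} equals
\[
\delta\,\chi\Big(\frac xL\Big)\chi\Big(\frac yL\Big)
\varphi\bigg([x],\frac{[y]-[x]}\delta\bigg)+o(\delta).
\]
Both the integral and this main term vanish unless $x_0,y_0\asymp L$ and $|[x]-[y]|\ll\delta$. By Lemma \ref{L4} the errors add up to $o(\delta^dL^{2d})=o(A^d)$.

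To evaluate $\int\Psi$, substitute $\xi=(t,tp)$, $t'=\lambda t$ and $\overline v=v_0p+t'u$. Then $\xi_0\,d\xi\,dv\,d\lambda=(tt')^n\,dt\,dt'\,dp\,du\,dv_0$. Proposition \ref{P7} thus yields
\begin{multline}\label{6.3}
\lim_{L\to\infty}\frac1{\delta^nL^{2d}}\sum_{[x]\neq[y]}w(x,y)
\chi\Big(\frac xL\Big)\chi\Big(\frac yL\Big)
\varphi\bigg([x],\frac{[y]-[x]}\delta\bigg)\\
=c_w\int_P\int_{\R^n}\varphi(p,u)
\bigg(\int_0^\infty\chi(t,tp)\,t^n\,dt\bigg)^2du\,dp .
\end{multline}

By Lemma \ref{L4}, the pairs with $x_0\leqslant\veps L$ or $y_0\leqslant\veps L$ contribute $O(\veps^d)$ to \eqref{1.2}. For the remaining pairs, $x/L$ and $y/L$ lie in a fixed compact subset of $V$ when $L$ is large. There we approximate the indicator function of $\{\ell\leqslant1\}$ from above and from below by functions $\chi$, and then let $\veps\to0$. The inner integral in \eqref{6.3} tends to
\[
\int_0^{1/\ell(1,p)}t^n\,dt=\rho(p),
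\]
which proves both theorems. \qed

\section{Simple closed geodesics in small balls}\label{S7}

It remains to prove Corollary \ref{C1}. We write $N=N_L(p,s)$, and use $\mathbb E$ and $\mathbb P$ for the mean and the probability over $p\in K$.

\subsection{The first two moments}
Let $1\ll s=o(L^d)$ and define $\delta$ by $\delta^nL^d=s$. Then $\delta\to0$ and $\delta L^2\gg L^{2-d/n}\to\infty$. The ball defining $N$ is $p+\delta B_p$, where $B_p$ is the ball about the origin of volume $1/(c_\OO\rho(p))$. Its radius is a continuous function of $p$, so \eqref{1.1} gives $\mathbb E N\sim s$.

For the second moment, the probability that this ball contains both $[\alpha]$ and $[\beta]$ is approximated by $\delta^n\varphi([\alpha],([\beta]-[\alpha])/\delta)$, where
\[
\varphi(p,u)=\frac{1_K(p)}{\Vol(K)}\Vol\big(B_p\cap(B_p+u)\big).
\]
More precisely, for large $L$ it is bounded above and below by such expressions, with continuous compactly supported functions arbitrarily close to $\varphi$ in $L^1$. Distinct elements of $\OO$ are not proportional, since they have the same weights. Theorem \ref{T1} therefore gives
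\[
\mathbb E\big(N(N-1)\big)\sim\delta^{2n}L^{2d}\,
\frac1{\Vol(K)}\int_Kc_\OO^2\rho(p)^2\Vol(B_p)^2\,dp=s^2 .
\]
This proves (i), and (ii) follows by Chebyshev's inequality. For fixed $s$ the Cauchy--Schwarz inequality gives
\[
\mathbb P(N>0)\geqslant\frac{(\mathbb EN)^2}{\mathbb E(N^2)}=\frac s{1+s}+o(1),
\]
which is the upper bound in (iii).

\subsection{Empty balls}
The lower bound in (iii) comes from the empty strips along rational hyperplanes. Choose $C$ so that $x_0\leqslant CL$ for all $x\in\OO_L$, and so that $B_p$ has radius at most $C$ for all $p\in K$. Denote
\[
\theta=\frac1{3CL},\qquad R=\frac\theta{C\delta},\qquad\text{so that}\quad R^n\asymp\frac Ls .
\]
For a primitive $k\in\Z^n$ with $k_1>0$ and $R/2<|k|\leqslant R$, let $E_k$ be the set of $p\in K$ for which the fractional part of $k\cdot p$ lies in $(\theta,2\theta)$.

Suppose that $p\in E_k$, and that $[x]\in p+\delta B_p$ for some $x\in\OO_L$. Then $0<k\cdot[x]-l<3\theta$ for an integer $l$. Multiplying by $x_0$ produces an integer strictly between $0$ and $1$, which is impossible. Hence $N=0$ on $E_k$.

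There are $\asymp L/s$ vectors $k$, and $\Vol(E_k)\asymp1/L$ for large $L$. Any two of them, $k\neq k'$, are linearly independent. So the map $p\mapsto(k\cdot p,k'\cdot p)$ takes Haar measure on $\R^n/\Z^n$ to Haar measure on $\R^2/\Z^2$, and $\Vol(E_k\cap E_{k'})\ll1/L^2$. By the Cauchy--Schwarz inequality,
\[
\Vol\bigg(\bigcup_kE_k\bigg)\geqslant
\frac{\big(\sum_k\Vol(E_k)\big)^2}{\sum_{k,k'}\Vol(E_k\cap E_{k'})}
\gg\frac{s^{-2}}{s^{-1}+s^{-2}}\gg\frac1s .
\]
This completes the proof of Corollary \ref{C1}. \qed

\end{document}
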